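\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\vol}{vol}

\title{\bf Arboricity games: the nucleolus in deterministic\\ almost-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the arboricity game of a graph with $n$ vertices and $m$ edges, the edges share the cost of a smallest forest cover.
Xiao and Fang computed the nucleolus of this game in $O(n^4m\log(2+\frac{n^2}{m}))$ time when the core is nonempty, and recent work gives polynomial algorithms without that assumption.
We give a deterministic algorithm that computes the nucleolus of every arboricity game in $m^{1+o(1)}$ time, which is optimal up to the subpolynomial factor.
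The algorithm rests on a localization theorem for directed networks: all minimum rooted cuts can be confined to regions of almost-linear total size, one region for each vertex.
The theorem also gives deterministic almost-linear algorithms for the fractional arboricity and for the global minimum cut of a digraph with polynomially bounded capacities.
The earlier almost-linear algorithms for these two problems are randomized.
\end{abstract}

\section{Introduction}

Covering the edges of a graph by as few forests as possible is a classical problem, and its optimal value is the arboricity.
Xiao and Fang \cite{XF23} turned it into a cost-sharing problem.
In their arboricity game each edge is a player, and a set of edges costs as much as the number of forests needed to cover it.

The nucleolus \cite{Schm69} divides the total cost so that the worst-treated coalition is treated as well as possible, then the second worst, and so on.
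It is the outcome of a sequence of linear programs of exponential size \cite{MPS79}.
Computing it takes polynomial time for spanning connectivity games \cite{ALPS09}, network strength games \cite{BB20} and weighted matching games \cite{KPT20}, and is NP-hard for minimum spanning tree games \cite{FKK98}.
For arboricity games with a nonempty core, Xiao and Fang \cite{XF23} obtained the bound $O(n^4m\log(2+\frac{n^2}{m}))$.
They read the nucleolus from the prime partition, a partially ordered partition of the edges that describes all densest subgraphs.
Ebert and Ellerbrock \cite{EE26} found a polynomial algorithm that also handles an empty core.
Liu, Xiao and Fang \cite{LXF26} then showed that the prime partition determines the nucleolus in all cases, and for all matroids.
Their polynomial algorithm runs matroid union on up to $m^2$ copies of the edges.

The coordinates of the nucleolus add up to the arboricity, so any algorithm must at least compute that number.
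Gabow \cite{Gabo98} does this deterministically in $\tilde O(nm)$ time.
Randomized almost-linear algorithms appeared only recently.
Fleischmann, Li, Saranurak and Wang \cite{FLSW26} gave one for the directed minimum cut, and hence for the arboricity by the reduction in \cite{CFLLP25}.
Chandrasekaran and Sagar \cite{CS26} gave one for the fractional arboricity and the canonical cut hierarchy.
This hierarchy does not determine the prime partition: when the whole graph is a densest subgraph, the hierarchy is a single split into vertices.

This paper makes two contributions.
The first is a deterministic $m^{1+o(1)}$-time algorithm for the nucleolus of every arboricity game (Theorem \ref{thm:main}).
We know of no earlier almost-linear algorithm for this problem, even with randomization and a nonempty core.
The second is the tool behind it, a deterministic localization of all minimum rooted cuts of a directed network (Theorem \ref{thm:local}).
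It yields what are, to our knowledge, the first deterministic almost-linear algorithms for the directed global minimum cut (Corollary \ref{cor:mincut}) and for the arboricity and fractional arboricity (Lemma \ref{lem:rho}).
For the directed minimum cut, the classical deterministic bounds are $\tilde O(nm)$ \cite{HO94} and, for unit capacities and cut value $\lambda$, $\tilde O(\lambda m)$ \cite{Gabo95}.

The main new step is the construction of a small set of vertices, called anchors, such that every set avoiding the anchors has a cut capacity that is large in proportion to its size (Lemma \ref{lem:anchor}).
The surrounding steps draw on earlier ideas.
Directed expander hierarchies are due to Bernstein, Blikstad, Saranurak and Tu \cite{BBST24}.
Their weak form with star shortcuts comes from \cite{BBLST25}, and Jiang, Long, Saranurak and Wang \cite{JLSW25} used such hierarchies to approximate rooted cuts.
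Our two passes around each star resemble the DAG projections of Haeupler, Jiang and Saranurak \cite{HJS26}.
Our divide and conquer over terminals is in the spirit of Li and Panigrahi \cite{LP20} and Quanrud \cite{Quan26}.
Grouping cuts by their first vertex goes back to Hao and Orlin \cite{HO94}, and representing all minimum cuts by a poset was developed by Gabow \cite{Gabo16}.

Section \ref{sec:prelim} fixes notation and states the results we use.
Section \ref{sec:prime} reviews the prime partition and the formula for the nucleolus.
Section \ref{sec:cuts} proves the localization theorem.
Section \ref{sec:nucleolus} applies it to compute the nucleolus, and Section \ref{sec:conclusion} lists what remains open.

\section{Preliminaries}
\label{sec:prelim}

Let $G=(V,E)$ be a loopless graph with $n$ vertices and $m\geq1$ edges.
Parallel edges are allowed and are counted individually.
We delete isolated vertices, so $n\leq 2m$.
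For $U\subseteq V$, let $E(U)$ be the set of edges with both ends in $U$, and let $m(U)=|E(U)|$.
Let $r$ be the rank function of the graphic matroid.
The \emph{fractional arboricity} is
\[
\rho=\max_{U\subseteq V,\ |U|\geq2}\frac{m(U)}{|U|-1}=\max_{\emptyset\neq F\subseteq E}\frac{|F|}{r(F)},
\]
and the arboricity is $a(G)=\lceil\rho\rceil$ by the theorem of Nash-Williams \cite{NW64}.
For a vector $x$ we write $x(S)=\sum_{i\in S}x_i$, and $\chi^S$ is the incidence vector of $S$.

The \emph{arboricity game} $\Gamma_G$ has player set $E$, and the cost $\gamma(S)$ of a coalition $S\subseteq E$ is the least number of forests covering $S$.
An \emph{allocation} is a vector $x\in\mathbb R^E_{\geq0}$ with $x(E)=a(G)$.
The \emph{excess} of $S$ at $x$ is $\gamma(S)-x(S)$.
The \emph{core} consists of the allocations with no negative excess, and it is nonempty exactly when $\rho$ is an integer \cite{XF23}.
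List the excesses of all $S\neq\emptyset,E$ in nondecreasing order.
The \emph{nucleolus} is the unique allocation for which this list is lexicographically largest.

A \emph{network} $D$ is a loopless digraph on $V\cup\{s\}$ with nonnegative integer capacities $c$ and no arc entering the root $s$.
An arc is \emph{inner} if both its ends are in $V$.
For $U\subseteq V$, let $f(U)$ be the total capacity of the arcs entering $U$.
The function $f$ is submodular.
Let $\lambda^*$ be its minimum over nonempty sets; a nonempty set attaining $\lambda^*$ is a \emph{minimum rooted cut}.
Let $\vol(v)$ be one plus the number of arcs entering $v$, including those of capacity zero.
The \emph{size} of $D$ is $\vol(V)$.

All algorithms below are deterministic and run on a RAM with words of logarithmic length.
Logarithms are binary.
We use two algorithmic results as black boxes.

\begin{theorem}[van den Brand et al.\ \cite{vdB23}]
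\label{thm:flow}
In a digraph with $M$ arcs and integer capacities at most $C$, where $C\geq2$, an integral maximum flow can be found in $M^{1+o(1)}\log C$ time.
\end{theorem}

Thus flow problems of total size $M^{1+o(1)}$ with capacities $M^{O(1)}$ take $M^{1+o(1)}$ time altogether.
The sink sides of the minimum cuts of a flow problem are closed under union and intersection.
Given a maximum flow, the largest of them can be found in linear time, and so can a maximal chain of them, listed by its successive differences \cite{PQ80}.

A directed multigraph is a \emph{$\phi$-expander} if every vertex set $S$ is entered by at least $\phi\min\{\deg(S),\deg(\bar S)\}$ arcs.
Here $\bar S$ is the complement of $S$, and $\deg(S)$ is the sum of the in-degrees and out-degrees in $S$.

\begin{theorem}[Bernstein, Probst Gutenberg and Saranurak \cite{BPS20}]
\label{thm:game}
Let a set of $t\geq2$ points be given.
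\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a deterministic strategy for the following game of $O(\log t)$ rounds.
In each round the strategy spends $t^{1+o(1)}$ time and names two disjoint sets $S_1,S_2$ of points with $|S_1|=|S_2|$.
An adversary replies with a perfect matching directed from $S_1$ to $S_2$ and one directed from $S_2$ to $S_1$.
Whatever the replies, the union $W$ of all the matchings is a $t^{-o(1)}$-expander without isolated points.
\item Given such a $W$ and a set $\Phi$ of its arcs, one can find in $t^{1+o(1)}$ time a set $S$ of points with $\deg(S)\leq t^{o(1)}|\Phi|$ such that $(W-\Phi)-S$ is a $t^{-o(1)}$-expander.
\end{enumerate}
\end{theorem}

Part (i) is the directed cut-matching game \cite[Theorem 7.1]{BPS20}.
Part (ii) is directed expander pruning \cite[Theorem 6.1]{BPS20}, with its trade-off parameter tending to infinity sufficiently slowly.

\section{The prime partition and the nucleolus}
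\label{sec:prime}

The results of this section are due to \cite{XF23,LXF26}.
We include a short proof of the formula for the nucleolus to keep the paper self-contained.

Let $\mathcal L=\{F\subseteq E:|F|=\rho\, r(F)\}$.
Since $\rho\,r(F)-|F|$ is nonnegative and submodular, $\mathcal L$ is closed under union and intersection.
Let $E_0$ be the set of edges lying in no member of $\mathcal L$.
For $e\notin E_0$, let $C_e$ be the smallest member containing $e$.
The \emph{prime sets} are the classes of edges with the same $C_e$, and together with $E_0$ they form the \emph{prime partition}.
For distinct prime sets we write $P\prec Q$, and call $Q$ an \emph{ancestor} of $P$, if $Q\subseteq C_e$ for $e\in P$.
The members of $\mathcal L$ are exactly the unions of prime sets that are closed under taking ancestors.
In particular, for $e\in P$ both $C_e$ and $C_e\setminus P$ are in $\mathcal L$, so $b_P=|P|/\rho$ is a positive integer.

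The \emph{height} $h_P$ is the largest number of prime sets in a chain $P_1\prec P_2\prec\dots\prec P$.
Define $h\in\mathbb Z^E$ by $h_e=h_P$ for $e\in P$ and $h_e=0$ for $e\in E_0$.

\begin{theorem}[Xiao and Fang \cite{XF23} for a nonempty core; Liu, Xiao and Fang \cite{LXF26}]
\label{thm:formula}
The nucleolus of $\Gamma_G$ is $a(G)\,h/h(E)$.
\end{theorem}

\begin{proof}
Let $k=a(G)$.
If $k=1$, then $G$ is a forest and $h=\chi^E$.
For $m\geq2$ the least excess is $\min_e x_e$, which only the uniform allocation maximizes, and the case $m=1$ is trivial.

Assume $k\geq2$, and put $j=k-1<\rho$ and $\epsilon_1=j(1-k/\rho)\leq0$.
The sets of cost at most $j$ are the independent sets of a matroid with rank function $r_j(F)=\min_{F'\subseteq F}(|F\setminus F'|+j\,r(F'))$ \cite{Schr03}.
From $|F'|\leq\rho\, r(F')$ and $j<\rho$ we get
\begin{equation}
\label{eq:union}
r_j(F)\geq j|F|/\rho,\quad\text{with equality if and only if }F\in\mathcal L.
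\end{equation}
Let $\mathcal K$ be the cone generated by the vectors $\chi^F$ with $F\in\mathcal L$, and let $\mathcal X=\{x\in\mathcal K:x(E)=k\}$.
Splitting a vector into its level sets shows that $\mathcal K$ consists of the vectors that vanish on $E_0$, have a constant value $x_P\geq0$ on each prime set $P$, and satisfy $x_P\leq x_Q$ for $P\prec Q$.
Since $|S\cap F|\leq\gamma(S)r(F)$,
\begin{equation}
\label{eq:cone}
x(S)\leq\gamma(S)\,x(E)/\rho\qquad(x\in\mathcal K,\ S\subseteq E).
\end{equation}

We first show that the nucleolus lies in $\mathcal X$.
At a point of $\mathcal X$ every excess is at least $\epsilon_1$: use \eqref{eq:cone} if $\gamma(S)\leq j$, and note that the excess is $x(E\setminus S)\geq0$ if $\gamma(S)=k$.
So the nucleolus $x$ also has all excesses at least $\epsilon_1$, and hence $x(S)\leq jk/\rho$ whenever $\gamma(S)\leq j$.
By \eqref{eq:union}, the vector $(j/\rho)\chi^E$ lies in the matroid polytope $\{y\geq0:y(F)\leq r_j(F)\text{ for all }F\}$.
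Its inner product with $x$ is $jk/\rho$, so it maximizes $x\cdot y$ over that polytope.
Its tight constraints are those with $F\in\mathcal L$, so $x\in\mathcal K$ by duality.

If there is only one prime set, $\mathcal X$ is a point and we are done.
Otherwise call $S$ \emph{variable} if $x(S)$ is not constant on $\mathcal X$.
For $x\in\mathcal X$, let $\Delta(x)$ be the least of the numbers $x_Q$ and the differences $x_Q-x_P$ with $P\prec Q$.
We claim that the least excess of a variable coalition at $x$ is $\epsilon_1+\Delta(x)$.

Let $S$ be variable and $i=\gamma(S)$.
If $i=k$, then $E\setminus S\not\subseteq E_0$, so the excess is at least $\Delta(x)\geq\epsilon_1+\Delta(x)$.
If $i\leq j$, then $|S\cap F|\leq i\,r(F)-1$ for some $F\in\mathcal L$, because otherwise $x(S)=ik/\rho$ throughout $\mathcal X$.
The vector $x-\Delta(x)\chi^F$ is in $\mathcal K$.
Applying \eqref{eq:cone} to it gives $x(S)\leq ik/\rho-\Delta(x)$, so again the excess is at least $\epsilon_1+\Delta(x)$.

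For the reverse inequality, start with $y_R=jb_R$ for all prime sets $R$.
Decrease $y_Q$ by one and, optionally, increase $y_P$ by one for some $P\prec Q$.
For any collection of prime sets with union $F$, the sum of the $y_R$ is at most $r_j(F)$.
This follows from \eqref{eq:union}, where the inequality is strict if $F$ contains $P$ but not $Q$.
By Rado's theorem \cite{Schr03}, some $S\subseteq E\setminus E_0$ has $\gamma(S)\leq j$ and $|S\cap R|=y_R$ for all $R$.
Its excess is at most $\epsilon_1+x_Q$ or $\epsilon_1+x_Q-x_P$, respectively.
It is variable, because $\mathcal K$ is full-dimensional in the coordinates $x_R$ and neither $x_Q$ nor $x_Q-x_P$ is a multiple of $\sum_R|R|x_R$.
This proves the claim.

The other coalitions have the same excesses throughout $\mathcal X$, so the nucleolus maximizes $\Delta$ on $\mathcal X$.
Every $x\in\mathcal X$ satisfies $x\geq\Delta(x)h$.
Hence $\Delta(x)\leq k/h(E)$, with equality exactly at $x=kh/h(E)$.
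\end{proof}

\section{Minimum rooted cuts}
\label{sec:cuts}

This section concerns directed networks only.
In Subsection \ref{sec:decomposition} we derive an expander decomposition from Theorems \ref{thm:flow} and \ref{thm:game}.
In Subsection \ref{sec:shortcut} we iterate it to approximate the network by one that is built from acyclic pieces and hubs.
Both constructions follow known patterns \cite{BBST24,BBLST25}, and we prove the deterministic versions that we need.
In Subsection \ref{sec:anchors} we choose the anchors, and in Subsection \ref{sec:localization} we use them to localize the minimum cuts exactly.

Throughout this section, $D$ is a network of size at most $M$ and $\lambda$ is a positive integer.
The capacities and $\lambda$ are at most $M^{O(1)}$.
Arcs of capacity zero are ignored until Subsection \ref{sec:localization}.
Put $K=2^{4+\lceil\sqrt{\log M}\rceil}$.

\subsection{Decomposing a network}
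\label{sec:decomposition}

\begin{lemma}[Expander decomposition]
\label{lem:decomposition}
Given a nonempty set $F$ of inner arcs, one can find in $M^{1+o(1)}$ time a set $F'$ of inner arcs with $c(F')\leq 7c(F)/K$ and the following property.
Let $w(X)$ be the capacity of the arcs of $F\setminus F'$ with head in $X$.
Then for every $Z\subseteq V$,
\begin{equation}
\label{eq:expansion}
\sum_{C}\min\{w(C\cap Z),\,w(C\setminus Z)\}\leq\beta_1 f(Z),
\end{equation}
where $C$ ranges over the strong components of $D-s-F'$ and $\beta_1=M^{o(1)}$.
\end{lemma}

\begin{proof}
Let $\omega=c(F)/(KM)$.
Put all inner arcs of capacity less than $\omega$ into $F'$ and disregard them from now on.
For every other inner arc $a$, let $\bar c_a=\lfloor c_a/\omega\rfloor$, so that $\omega\bar c_a\leq c_a\leq2\omega\bar c_a$.
For each such arc in $F$, place $\bar c_a$ \emph{tokens} at its head.
There are at most $KM$ tokens.

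We will play the game of Theorem \ref{thm:game} on sets of at most $KM$ tokens.
After pruning, we also remove the points that have become isolated; there are at most $2|\Phi|+\deg(S)$ of them.
Choose $\xi=M^{o(1)}$ so that every such game has at most $\xi$ rounds, at most $\xi|\Phi|$ points are removed in total, and the remaining graph is a $\xi^{-1}$-expander.
Put $\eta=1/(2K\xi^2)$ and $\Lambda=K\lceil\log(KM)\rceil$.

We split $V$ recursively into pieces.
A piece with at most one token is final.
On a piece $Y$ with $t\geq2$ tokens, play the game on its tokens.
When $S_1,S_2$ are named, compute a maximum flow in $D[Y]$ with capacities $\Lambda\bar c$, in which each token of $S_1$ supplies at most one unit and each token of $S_2$ absorbs at most one.
Compute a second flow with $S_1$ and $S_2$ interchanged.

Suppose that one of these flows has value less than $|S_1|-\eta t$.
Let $(Y_1,Y_2)$ be a minimum cut with source side $Y_1$, and let $\bar c(Y_1,Y_2)$ be the rounded capacity of the arcs from $Y_1$ to $Y_2$.
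The value of the cut is $\Lambda\bar c(Y_1,Y_2)$ plus the number of supplying tokens in $Y_2$ and of absorbing tokens in $Y_1$.
Hence each of $Y_1,Y_2$ holds more than $\eta t+\Lambda\bar c(Y_1,Y_2)$ tokens.
We stop the game, put the arcs from $Y_1$ to $Y_2$ into $F'$, and recurse on $Y_1$ and $Y_2$.

Otherwise, path decompositions of the two flows give two partial matchings.
Their endpoints can be found in near-linear time with dynamic trees \cite{ST83}.
Complete each to a perfect matching by at most $\eta t$ arbitrary arcs, add these arcs to $\Phi$, and continue the game.
If the game reaches its end, then $|\Phi|\leq2\xi\eta t$.
We prune, discard the at most $\xi|\Phi|\leq t/K$ removed tokens, and declare $Y$ final.
Each arc of the remaining expander corresponds to a path in $D[Y]$, and these paths use an arc $a$ at most $2\xi\Lambda\bar c_a$ times.
So if $t'(X)$ denotes the number of kept tokens in $X$, every final piece satisfies
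\begin{equation}
\label{eq:piece}
\min\{t'(Y\cap Z),\,t'(Y\setminus Z)\}\leq2\xi^2\Lambda\,\bar c(Y\setminus Z,\,Y\cap Z).
\end{equation}
Finally, put into $F'$ each arc of $F$ that has lost more than half of its tokens.

We now bound $c(F')$.
The arcs of capacity less than $\omega$ contribute at most $\omega M$.
Charge each split to the tokens on the side with fewer tokens, at most $1/\Lambda$ per token.
A token is charged at most $\log(KM)$ times, so the splits remove rounded capacity at most $M$ and contribute at most $2\omega M$.
At most $M$ tokens are discarded, so the last step contributes at most $4\omega M$.
The total is at most $7\omega M=7c(F)/K$.

Each strong component of $D-s-F'$ lies in one final piece, and $w(X)\leq4\omega\,t'(X)$ for every $X$.
A sum of minima is at most the minimum of the sums.
Therefore summing \eqref{eq:piece} over the final pieces gives \eqref{eq:expansion} with $\beta_1=8\xi^2\Lambda$.

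Each side of a split has at most $(1-\eta)t$ tokens, so the recursion has depth $O(\eta^{-1}\log M)=M^{o(1)}$.
The pieces at one depth are disjoint and take $M^{1+o(1)}$ time together.
\end{proof}

\subsection{The shortcut network}
\label{sec:shortcut}

We now add new nodes, called \emph{hubs}, to obtain a network $\hat D$ with cut function $\hat f$.
Its capacities are again denoted by $c$.

\begin{lemma}[Shortcut network]
\label{lem:shortcut}
In $M^{1+o(1)}$ time one can construct a network $\hat D$ of size $M^{1+o(1)}$ on $V\cup\{s\}$ and a set of hubs, together with node sets called \emph{blocks} of depths $0,\dots,L$, where $L=O(\sqrt{\log M})$, such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The blocks of depth $0$ are the singletons of $V$, blocks of equal depth are disjoint, and the only block of depth $L$ consists of all nodes except $s$.
\item A block $B$ of depth $i\geq1$ is the disjoint union of a hub $z$ and blocks $B_1,\dots,B_t$ of depth $i-1$.
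Every arc between two of $B_1,\dots,B_t$ goes from the smaller index to the larger.
Every arc at $z$ has its other end in $B\cap V$, and the capacity entering $z$ equals the capacity leaving $z$.
\item Every node set $\hat Z\not\ni s$ satisfies $\hat f(\hat Z)\geq f(\hat Z\cap V)$.
Every $Z\subseteq V$ equals $\hat Z\cap V$ for some $\hat Z\not\ni s$ with $\hat f(\hat Z)\leq\beta_2f(Z)$, where $\beta_2=M^{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_0$ be the set of inner arcs, and obtain $F_{i+1}$ from $F_i$ by Lemma \ref{lem:decomposition}.
The total capacity falls by a factor of at least $K/7$ in each step, so we reach $F_{L-1}=\emptyset$ with $L=O(\sqrt{\log M})$.
The \emph{level} of an inner arc is the largest $i$ for which it lies in $F_i$.
For $0\leq i<L$, the \emph{$i$-clusters} are the strong components of the digraph on $V$ formed by the inner arcs of level less than $i$.
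The only $L$-cluster is $V$.
Clusters with different indices are regarded as different.

For an $i$-cluster $C$ with $i\geq1$, let $F_C$ be the set of arcs of level $i-1$ with both ends in $C$.
Create a hub $z_C$, and replace each $(u,v)\in F_C$ by two arcs $(u,z_C)$ and $(z_C,v)$ of the same capacity.
The block of an $i$-cluster $C$ consists of $C$ and the hubs of all $i'$-clusters contained in $C$ with $1\leq i'\leq i$.
This gives (a), and all of (b) except for the order of the blocks.

An arc between two of $B_1,\dots,B_t$ is an unreplaced arc of $D$ with both ends in $C$.
If its level $\ell$ were at least $i-1$, both ends would lie in one $(\ell+1)$-cluster and it would have been replaced.
So it belongs to the digraph whose strong components are the $(i-1)$-clusters.
A topological order of these components gives (b).

If a replaced arc enters $\hat Z\cap V$, then one of its two halves enters $\hat Z$.
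This proves the first part of (c).
For the second, let $w_C(X)$ be the capacity of the arcs of $F_C$ with head in $X$.
Add $z_C$ to $Z$ exactly when $w_C(C\setminus Z)<w_C(C\cap Z)$, and call the result $\hat Z$.
If $z_C\notin\hat Z$, the arcs at $z_C$ contribute $w_C(C\cap Z)$ to $\hat f(\hat Z)$.
If $z_C\in\hat Z$, they contribute the capacity of the arcs of $F_C$ with tail outside $Z$.
This is at most $w_C(C\setminus Z)$ plus the capacity of the arcs of $F_C$ entering $Z$.
Hence
\[
\hat f(\hat Z)\leq f(Z)+\sum_C\min\{w_C(C\cap Z),\,w_C(C\setminus Z)\}.
\]
For $1\leq i<L$, the $i$-clusters refine the strong components of $D-s-F_i$, and their sets $F_C$ lie in $F_{i-1}\setminus F_i$.
By \eqref{eq:expansion} they contribute at most $\beta_1f(Z)$ to the sum, and the $L$-cluster contributes nothing.
So (c) holds with $\beta_2=1+L\beta_1$.
\end{proof}

\subsection{Choosing anchors}
\label{sec:anchors}

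The next lemma is easy for an acyclic network with $\lambda^*\geq\lambda$.
Visit the vertices in reverse topological order.
If the demand accumulated at a vertex is at least $\lambda$, make that vertex an anchor and let it supply the demand.
Otherwise pass the demand back along the entering arcs, which have enough capacity.
The difficulty in general is that demand accumulates at hubs, which are not vertices of $D$.
We overcome it by asking a hub to receive twice as much flow as it can send out, which reveals sources that are able to feed it.

\begin{lemma}[Anchors]
\label{lem:anchor}
There is a number $\beta=M^{o(1)}$ with the following property.
Given demands $\sigma\in\mathbb Z^V_{\geq0}$ of value $M^{O(1)}$, one can in $M^{1+o(1)}$ time either report correctly that $\lambda^*<\lambda$, or find $R\subseteq V$ such that
\[
|R|\leq\sigma(V)/\lambda\qquad\text{and}\qquad\sigma(Z)\leq\beta f(Z)\quad\text{for all }Z\subseteq V\setminus R.
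\]
\end{lemma}

\begin{proof}
We work in $\hat D$.
Let $B$ be a block with demands $\sigma$ on $B\cap V$.
A \emph{solution} consists of an integral flow $g\geq0$ on the arcs with head in $B$ and integral supplies $\pi$ on $B\cap V$, each of which is either $0$ or at least $\lambda$, such that
\begin{equation}
\label{eq:balance}
\pi_v+g(\text{arcs entering }v)=\sigma_v+g(\text{arcs from }v\text{ to }B)\qquad(v\in B).
\end{equation}
At hubs we put $\pi_v=\sigma_v=0$.
We show by induction that for a block of depth $i$ and any demands we can find a solution with $g\leq4^ic$, or report that $\lambda^*<\lambda$.
Any report ends the whole algorithm.

Let $B=\{v\}$.
If $\sigma_v\geq\lambda$, put $\pi_v=\sigma_v$.
Otherwise distribute $\sigma_v$ over the arcs entering $v$ within their capacities.
If that is impossible, then $f(\{v\})<\lambda$ and we report.

Now let $B$ have depth $i\geq1$, hub $z$ and sub-blocks $B_1,\dots,B_t$.
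Put $\kappa=4^{i-1}$, and let $c_z$ be the capacity entering $z$.
A \emph{sweep} for given demands solves $B_t,B_{t-1},\dots,B_1$ in this order.
Before a sub-block is solved, the demand of each of its vertices $v$ is increased by the flow already placed on the arcs from $v$ to sub-blocks of larger index.
By Lemma \ref{lem:shortcut}(b), the combined flow satisfies \eqref{eq:balance} at every node of $B$ except $z$.
It is at most $\kappa c$ and vanishes on the arcs entering $z$.
We perform three steps.

\emph{Step 1.}
Sweep for $\sigma$, obtaining $(g_1,\pi_1)$.
The flow leaving $z$ is some number $d\leq\kappa c_z$.
It remains to deliver a net amount $d$ to $z$.

\emph{Step 2.}
Give each $v\in B\cap V$ a new demand equal to $2\kappa$ times the capacity from $v$ to $z$, and sweep for these demands alone.
Then put flow $2\kappa c_a$ on each arc $a$ entering $z$.
The result $(g',\pi')$ satisfies \eqref{eq:balance} with zero demands at every node except $z$.
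The net inflow at $z$ is at least $2\kappa c_z-\kappa c_z\geq d$.
Thus $g'$ carries at least $d$ units to $z$ from its \emph{sources}, which are the vertices with $\pi'_v>0$ and the arcs entering $B$.

Select the amounts of these sources one after another until the total is $d$, truncating the last amount if necessary.
If the last source is a vertex and its selected amount is less than $\lambda$, drop it.
The selected total is $d-d'$, where $0\leq d'\leq d$ and $d'<\lambda$.
By flow decomposition, some flow $g_2\leq g'$ carries exactly the selected amounts to $z$, and one maximum flow computation finds it.
Let $\pi_2$ record the amounts selected at vertices.
Each of them is $0$ or at least $\lambda$.

\emph{Step 3.}
Place $d'$ units on the arcs entering $z$, at most $\kappa c_a$ on arc $a$.
This is possible because $d'\leq\kappa c_z$.
It creates demands of total $d'$ at the tails of these arcs, which lie in $B\cap V$.
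By one maximum flow computation with capacities $c$, try to meet these demands from outside $B$.
If this fails, some $\hat Z\subseteq B$ contains more demand than $\hat f(\hat Z)$.
Then $\hat Z\cap V\neq\emptyset$ and $f(\hat Z\cap V)\leq\hat f(\hat Z)<d'<\lambda$, so we report.
Otherwise let $g_3$ be the sum of this flow and the $d'$ units placed on the arcs entering $z$.

The pair $(g_1+g_2+g_3,\ \pi_1+\pi_2)$ is a solution.
The flow is at most $(\kappa+\kappa+1)c$ on the arcs that do not enter $z$, and at most $(2\kappa+\kappa+1)c$ on those that do.
Both bounds are at most $4^ic$, which completes the induction.

A block of depth $i$ is solved $2^{L-i}$ times.
Apart from the recursive calls, each time costs $O(1)$ flow computations on the arcs with head in that block.
All numbers stay bounded by $M^{O(1)}$.
Since $2^L=M^{o(1)}$, the total time is $M^{1+o(1)}$.

Finally, take the solution $(g,\pi)$ for the block of depth $L$, and let $R=\{v:\pi_v>0\}$.
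Summing \eqref{eq:balance} over all nodes gives $\lambda|R|\leq\pi(V)\leq\sigma(V)$.
For $Z\subseteq V\setminus R$, choose $\hat Z$ as in Lemma \ref{lem:shortcut}(c).
Summing \eqref{eq:balance} over $\hat Z$ gives
\[
\sigma(Z)\leq g(\text{arcs entering }\hat Z)\leq4^L\hat f(\hat Z)\leq4^L\beta_2f(Z).
\]
So the lemma holds with $\beta=4^L\beta_2$.
\end{proof}

\subsection{Localizing minimum cuts}
\label{sec:localization}

The approximation factor $\beta$ will affect only the sizes of the flow problems that we solve.
The output is exact.

\begin{theorem}[Localization]
\label{thm:local}
In $M^{1+o(1)}$ time one can decide whether $\lambda^*\geq\lambda$.
If so, one can also find an order $v_1,\dots,v_n$ of $V$ and sets $X_1,\dots,X_n\subseteq V$ with $\sum_i\vol(X_i)\leq M^{1+o(1)}$ such that every $U\subseteq V$ with $f(U)=\lambda$ is contained in $X_i$, where $v_i$ is the first vertex of $U$.
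\end{theorem}

\begin{proof}
Let $J=\lfloor\log M\rfloor+1$.
After multiplying $\lambda$ and all capacities by $2^J$, we may assume that $2^J$ divides $\lambda$.
Put $R_0=V$.
For $1\leq j\leq J$, let $R_j$ be the set given by Lemma \ref{lem:anchor} for $\sigma_v=2^{-j}\lambda\vol(v)$.
If some call reports $\lambda^*<\lambda$, we are done.
Otherwise $|R_j|\leq M/2^j$ for all $j$, and in particular $R_J=\emptyset$.

The \emph{grade} of $v$ is the largest $j$ with $v\in R_j$.
Order $V$ by nonincreasing grade.
Let $V_j$ be the set of vertices of grade $j$, and let $V_{\leq j}$ be the set of vertices of grade at most $j$.
Then $|V_j|\leq M/2^j$.
Since $V_{\leq j}$ avoids $R_{j+1}$,
\begin{equation}
\label{eq:volume}
\vol(Z)\leq2^{j+1}\beta f(Z)/\lambda\qquad(Z\subseteq V_{\leq j}).
\end{equation}

For each nonempty $V_j$, form a binary tree of subsets by halving $V_j$ repeatedly until singletons remain.
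We assign a region $X(I)$ to each set $I$ of this tree, from the top down.
Let $X'$ be the region of the parent of $I$, with $X'=V_{\leq j}$ when $I=V_j$.
Define $X(I)$ as the largest minimizer of
\[
\varphi_I(X)=f(X)-\lambda|X\cap I|\qquad(X\subseteq X').
\]
To compute it, merge all nodes outside $X'$ into $s$ and join each vertex of $I\cap X'$ to a new sink by an arc of capacity $\lambda$.
Then $X(I)$ is the largest sink side of a minimum cut, with the sink removed.
This flow problem has size $O(\vol(X'))$.

Since $\varphi_I(X(I))\leq\varphi_I(\emptyset)=0$, we have $f(X(I))\leq\lambda|I|$.
By \eqref{eq:volume}, $\vol(X(I))\leq2^{j+1}\beta|I|$.
So the regions at any one depth of the tree have total volume at most $2^{j+1}\beta|V_j|\leq2\beta M$.
There are $O(\log M)$ trees, each of depth $O(\log M)$.
Hence all the flow problems have total size $O(\beta M\log^2M)$.
The sets $X_i=X(\{v_i\})$ satisfy the required volume bound.

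Suppose now that $\lambda^*\leq\lambda$.
Let $U$ be a minimum rooted cut, let $v$ be its first vertex, and let $j$ be the grade of $v$.
Then $U\subseteq V_{\leq j}$.
We claim that $U\subseteq X(I)$ for every set $I\ni v$ of the tree.
By induction $U\subseteq X'$.
Write $X=X(I)$, so that $X\cup U\subseteq X'$.
If $X\cap U\neq\emptyset$, then $f(X\cap U)\geq\lambda^*=f(U)$, and submodularity gives $f(X\cup U)\leq f(X)$.
If $X\cap U=\emptyset$, then $f(X\cup U)\leq f(X)+\lambda$, and $X\cup U$ contains the additional vertex $v$ of $I$.
In both cases $\varphi_I(X\cup U)\leq\varphi_I(X)$.
As $X$ is the largest minimizer, $U\subseteq X$.

For $\lambda^*=\lambda$, the claim is the containment asserted in the theorem, and for $\lambda^*>\lambda$ that assertion is vacuous.
For $\lambda^*<\lambda$, the claim shows that the minimum of $\varphi_{\{v\}}$ is at most $\varphi_{\{v\}}(U)<0$.
Conversely, a negative value of some $\varphi_{\{v\}}$ exhibits a nonempty set with cut capacity less than $\lambda$.
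So the minima at the leaves decide whether $\lambda^*\geq\lambda$.
\end{proof}

\begin{corollary}
\label{cor:mincut}
A global minimum cut of a digraph with $n$ vertices, $m$ arcs and polynomially bounded integer capacities can be found deterministically in $(m+n)^{1+o(1)}$ time.
\end{corollary}

\begin{proof}
Fix a vertex $s$.
It suffices to find a minimum rooted cut in the digraph and in its reverse, each time deleting the arcs that enter $s$.
Binary search with Theorem \ref{thm:local} gives $\lambda^*$.
If $\lambda^*=0$, a graph search gives the cut.
Otherwise apply the theorem with $\lambda=\lambda^*$.
For each $i$ with $v_i\in X_i$, minimize $f(U)$ over $v_i\in U\subseteq X_i$ by one flow computation, and return the best set found.
\end{proof}

\section{Computing the nucleolus}
\label{sec:nucleolus}

By Theorem \ref{thm:formula}, we need to compute $\rho$ and the vector $h$.
In Subsection \ref{sec:orientation} we express the densest subgraphs of $G$ as minimum rooted cuts.
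In Subsection \ref{sec:primesets} we extract the prime sets from the regions of Theorem \ref{thm:local}.
In Subsection \ref{sec:heights} we find their heights without listing the ancestor relation, which may have quadratic size.

\subsection{From densest subgraphs to rooted cuts}
\label{sec:orientation}

The passage to a network is a known orientation argument; see \cite{Gabo98,CFLLP25}.

\begin{lemma}
\label{lem:rho}
In $m^{1+o(1)}$ time one can compute $\rho=p/q$ in lowest terms, together with a network $D$ on $V\cup\{s\}$ that has size $O(m)$ and capacities $m^{O(1)}$, contains the arcs $(u,v)$ and $(v,u)$ for each edge $uv$, and satisfies
\begin{equation}
\label{eq:cutfunction}
f(U)=p|U|-q\,m(U)\qquad(U\subseteq V).
\end{equation}
\end{lemma}

\begin{proof}
Let $p,q$ be any positive integers of value $m^{O(1)}$.
We describe a test for $\rho\leq p/q$.
By one flow computation, try to let each edge divide $q$ units between its ends so that no vertex receives more than $p$.
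If this fails, then $q\,m(U)>p|U|$ for some $U$, and so $\rho>p/q$.

Otherwise, for each edge $uv$, give the arc $(u,v)$ a capacity equal to the amount that this edge sends to $v$, and likewise for $(v,u)$.
Add an arc $(s,v)$ that brings the capacity entering $v$ up to $p$.
The arcs inside $U$ have total capacity $q\,m(U)$, so \eqref{eq:cutfunction} holds.
Hence $\rho\leq p/q$ if and only if $\lambda^*\geq p$, which Theorem \ref{thm:local} decides.

Binary search with $q=n^2$ places $\rho$ in an interval of length $n^{-2}$.
Two distinct fractions with denominators less than $n$ differ by more than $n^{-2}$.
So $\rho$ is the only such fraction in the interval, and we find it by trying each denominator.
Finally we build the network for $p/q=\rho$.
\end{proof}

We fix this network from now on.
Call a nonempty set $U\subseteq V$ \emph{tight} if $f(U)=p$, that is, if $m(U)=\rho(|U|-1)$.
Every singleton is tight, and the tight sets are exactly the minimum rooted cuts of $D$.

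\begin{lemma}
\label{lem:tight}
If $U$ and $U'$ are tight and intersect, then $U\cap U'$ and $U\cup U'$ are tight, and $E(U\cup U')=E(U)\cup E(U')$.
If $U$ is tight, then $E(U)\in\mathcal L$.
For each $e\notin E_0$ there is a smallest tight set $U_e$ containing both ends of $e$, and $C_e=E(U_e)$.
\end{lemma}

\begin{proof}
Let $\mu$ be the number of edges between $U\setminus U'$ and $U'\setminus U$.
By \eqref{eq:cutfunction},
\[
2p=f(U)+f(U')=f(U\cap U')+f(U\cup U')+q\mu\geq2p+q\mu,
\]
which proves the first statement.
The second follows from $\rho(|U|-1)=m(U)\leq\rho\,r(E(U))\leq\rho(|U|-1)$.

A component of a set $F\in\mathcal L$ with vertex set $U$ has at most $m(U)\leq\rho(|U|-1)$ edges.
Summed over the components, these bounds hold with equality.
So each component has edge set $E(U)$ with $U$ tight.
Applying this to the component of $C_e$ that contains $e$ shows that $U_e$ exists and that $E(U_e)\subseteq C_e$.
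The reverse inclusion holds because $e\in E(U_e)\in\mathcal L$.
\end{proof}

\subsection{Finding the prime sets}
\label{sec:primesets}

\begin{lemma}
\label{lem:primesets}
In $m^{1+o(1)}$ time one can list the prime sets as $P_1,\dots,P_t$ so that $P_1\cup\dots\cup P_i\in\mathcal L$ for every $i$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:local} to $D$ with $\lambda=p$.
Let $\mathcal U_i$ be the family of tight sets whose first vertex is $v_i$.
It contains $\{v_i\}$, and its members are exactly the minimizers of $f(U)$ subject to
\[
v_i\in U\subseteq X_i\setminus\{v_1,\dots,v_{i-1}\}.
\]
One flow computation of size $O(\vol(X_i))$ therefore gives a maximal chain
\[
\{v_i\}=U_{i,0}\subsetneq U_{i,1}\subsetneq\dots\subsetneq U_{i,\ell_i}
\]
in $\mathcal U_i$.
Its last set is the union of all members of $\mathcal U_i$.

Run through the rounds $i=n,n-1,\dots,1$, and within round $i$ through the steps $\ell=1,\dots,\ell_i$.
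In step $(i,\ell)$, mark all unmarked edges of $E(U_{i,\ell})$, and output them as one set if there are any.
These edges are found by scanning the arcs that enter vertices of $U_{i,\ell}\setminus U_{i,\ell-1}$.
So round $i$ takes $O(\vol(X_i))$ time, and the total time is $m^{1+o(1)}$.

After each step the marked edges form a union of members of $\mathcal L$, and hence a member of $\mathcal L$.
Thus every output set is a union of prime sets.
An edge $e\notin E_0$ is marked by the end of the round belonging to the first vertex of $U_e$.
It remains to show that two edges $e,e'$ marked in the same step $(i,\ell)$ lie in the same prime set.

We have $U_e\subseteq U_{i,\ell}$.
The first vertex of $U_e$ is $v_i$, since otherwise $e$ would have been marked in an earlier round.
Also $U_e\not\subseteq U_{i,\ell-1}$, since $e$ was unmarked before this step.
So $U_e\cup U_{i,\ell-1}$ is a member of $\mathcal U_i$ that properly contains $U_{i,\ell-1}$ and lies in $U_{i,\ell}$.
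By the maximality of the chain it equals $U_{i,\ell}$.
Lemma \ref{lem:tight} now gives $E(U_{i,\ell})=C_e\cup E(U_{i,\ell-1})$, and hence $e'\in C_e$.
By symmetry $e\in C_{e'}$, so $C_e=C_{e'}$.
\end{proof}

\subsection{Finding the heights}
\label{sec:heights}

Liu, Xiao and Fang \cite{LXF26} read the ancestor relation from the exchanges in all bases of a fractional cover.
Once the prime sets are listed as above, a single forest suffices.

\begin{lemma}
\label{lem:heights}
Given the list of Lemma \ref{lem:primesets}, all heights can be computed in $O(m\log^2n)$ time.
\end{lemma}

\begin{proof}
Build a maximal forest $T$ in $E\setminus E_0$ greedily, scanning $P_1,\dots,P_t$ in this order.
Every initial union of the list is in $\mathcal L$, so
\[
|T\cap P_i|=r(P_1\cup\dots\cup P_i)-r(P_1\cup\dots\cup P_{i-1})=|P_i|/\rho.
\]
For $e\notin E_0$, let $T[e]$ be the path in $T$ between the ends of $e$.
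Write $P\to Q$ if $P\neq Q$ and $T[e]$ meets $Q$ for some $e\in P$.

Any union $F$ of prime sets has $|T\cap F|=|F|/\rho$.
Hence $F\in\mathcal L$ if and only if $T\cap F$ spans $F$, that is, if and only if $T[e]\subseteq F$ for all $e\in F$.
So the members of $\mathcal L$ are the unions of prime sets that are closed under $\to$.
It follows that $\prec$ is the transitive closure of $\to$, and that
\begin{equation}
\label{eq:height}
h_Q=1+\max\bigl(\{0\}\cup\{h_P:P\to Q\}\bigr).
\end{equation}
Moreover, $P_i\to P_{i'}$ implies $i'<i$.

Give each edge of $T$ the label $0$, and process $i=t,t-1,\dots,1$.
Set $h_{P_i}$ to one plus the largest label in $T\cap P_i$.
Then, for each $e\in P_i$, raise every label on $T[e]$ that is below $h_{P_i}$ to $h_{P_i}$.
By induction this evaluates \eqref{eq:height}.
A heavy path decomposition of $T$ \cite{ST83} represents each $T[e]$ by $O(\log n)$ intervals of a fixed edge order.
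A segment tree raises the labels of an interval, or reads one label, in $O(\log n)$ time.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{thm:main}
Let $G$ be any loopless graph with $m$ edges.
The nucleolus of $\Gamma_G$ can be computed exactly by a deterministic algorithm in $m^{1+o(1)}$ time, whether or not the core is empty.
The same bound holds for the prime partition and the heights of the prime sets.
\end{theorem}

\begin{proof}
Compute $\rho$ and $D$ by Lemma \ref{lem:rho}, the prime sets by Lemma \ref{lem:primesets}, and their heights by Lemma \ref{lem:heights}.
By Theorem \ref{thm:formula}, edge $e$ pays $\lceil\rho\rceil h_e/h(E)$.
Its numerator and denominator have $O(\log m)$ bits.
\end{proof}

\begin{example}
Let $G$ consist of a triangle $Q$ and a path $P$ of three further edges joining two vertices of $Q$ through two new vertices.
Then $\rho=3/2$ and $a(G)=2$, so the core is empty.
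The tight sets other than singletons are $V(Q)$ and $V$, and the list of Lemma \ref{lem:primesets} is $Q,P$.
The forest $T$ takes two edges from each.
The tree path of the remaining edge of $P$ meets $Q$, so $h_P=1$ and $h_Q=2$.
Each edge of the triangle pays $4/9$, and each edge of the path pays $2/9$.
\end{example}

\section{Concluding remarks}
\label{sec:conclusion}

The nucleolus has $m$ coordinates, so Theorem \ref{thm:main} settles the deterministic complexity of computing it up to a factor $m^{o(1)}$.
We do not obtain a bound of the form $m\log^{O(1)}m$.
Subpolynomial factors enter through the maximum flow algorithm, through Theorem \ref{thm:game}, and through the factor $4^L$ in Lemma \ref{lem:anchor}.
Thus a faster flow algorithm alone would not give such a bound by our method.

The algorithm relies on the description of densest subgraphs as cuts, and it does not extend as it stands to matroids given by an oracle.
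Nor does it treat the game whose costs are fractional arboricities, for which the formula of Theorem \ref{thm:formula} fails \cite{XF23}.
Lemma \ref{lem:anchor} and Theorem \ref{thm:local} apply to arbitrary directed networks with polynomially bounded capacities, and they may help with other problems that involve all minimum cuts at once.

\begin{thebibliography}{99}
\small

\bibitem{ALPS09}
H.~Aziz, O.~Lachish, M.~Paterson, and R.~Savani.
Wiretapping a hidden network.
In \emph{WINE}, LNCS 5929, 438--446, 2009.

\bibitem{BB20}
M.~Ba\"iou and F.~Barahona.
Network strength games: the core and the nucleolus.
\emph{Math. Program.}, 180:117--136, 2020.

\bibitem{BBLST25}
A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak, and T.-W.~Tu.
Combinatorial maximum flow via weighted push-relabel on shortcut graphs.
arXiv:2510.17182, 2025.

\bibitem{BBST24}
A.~Bernstein, J.~Blikstad, T.~Saranurak, and T.-W.~Tu.
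Maximum flow by augmenting paths in $n^{2+o(1)}$ time.
In \emph{FOCS}, 2024. arXiv:2406.03648.

\bibitem{BPS20}
A.~Bernstein, M.~Probst Gutenberg, and T.~Saranurak.
Deterministic decremental reachability, SCC, and shortest paths via directed expanders and congestion balancing.
In \emph{FOCS}, 2020. Full version: arXiv:2009.02584.

\bibitem{vdB23}
J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg, S.~Sachdeva, and A.~Sidford.
A deterministic almost-linear time algorithm for minimum-cost flow.
In \emph{FOCS}, 2023.

\bibitem{CFLLP25}
R.~Cen, H.~Fleischmann, G.~Z.~Li, J.~Li, and D.~Panigrahi.
Fast algorithms for graph arboricity and related problems.
In \emph{FOCS}, 2025.

\bibitem{CS26}
K.~Chandrasekaran and H.~Sagar.
Canonical cut hierarchy in almost-linear time via reduction to max-flow.
arXiv:2611.08466, 2026.

\bibitem{EE26}
D.~Ebert and A.~Ellerbrock.
Nucleolus computation by non-zero-constrained optimization.
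Preprint, 2026.

\bibitem{FKK98}
U.~Faigle, W.~Kern, and J.~Kuipers.
Computing the nucleolus of min-cost spanning tree games is NP-hard.
\emph{Internat. J. Game Theory}, 27:443--450, 1998.

\bibitem{FLSW26}
H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang.
Directed global minimum cut in almost-linear time.
arXiv:2610.10898, 2026.

\bibitem{Gabo95}
H.~N.~Gabow.
A matroid approach to finding edge connectivity and packing arborescences.
\emph{J. Comput. System Sci.}, 50:259--273, 1995.

\bibitem{Gabo98}
H.~N.~Gabow.
Algorithms for graphic polymatroids and parametric $\bar s$-sets.
\emph{J. Algorithms}, 26:48--86, 1998.

\bibitem{Gabo16}
H.~N.~Gabow.
The minset-poset approach to representations of graph connectivity.
\emph{ACM Trans. Algorithms}, 12(2), 2016.

\bibitem{HJS26}
B.~Haeupler, Y.~Jiang, and T.~Saranurak.
DAG projections: reducing distance and flow problems to DAGs.
arXiv:2604.04752, 2026.

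\bibitem{HO94}
J.~Hao and J.~B.~Orlin.
A faster algorithm for finding the minimum cut in a directed graph.
\emph{J. Algorithms}, 17:424--446, 1994.

\bibitem{JLSW25}
Y.~Jiang, Y.~Long, T.~Saranurak, and B.~Wang.
Approximating directed minimum cut and arborescence packing via directed expander hierarchies.
arXiv:2512.05300, 2025.

\bibitem{KPT20}
J.~K\"onemann, K.~Pashkovich, and J.~Toth.
Computing the nucleolus of weighted cooperative matching games in polynomial time.
\emph{Math. Program.}, 183:555--581, 2020.

\bibitem{LP20}
J.~Li and D.~Panigrahi.
Deterministic min-cut in poly-logarithmic max-flows.
In \emph{FOCS}, 2020.

\bibitem{LXF26}
P.~Liu, H.~Xiao, and Q.~Fang.
Prime partitions of matroids and matroid covering games.
arXiv:2611.41094, 2026.

\bibitem{MPS79}
M.~Maschler, B.~Peleg, and L.~S.~Shapley.
Geometric properties of the kernel, nucleolus, and related solution concepts.
\emph{Math. Oper. Res.}, 4:303--338, 1979.

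\bibitem{NW64}
C.~St.~J.~A.~Nash-Williams.
Decomposition of finite graphs into forests.
\emph{J. London Math. Soc.}, 39:12, 1964.

\bibitem{PQ80}
J.-C.~Picard and M.~Queyranne.
On the structure of all minimum cuts in a network and applications.
\emph{Math. Program. Study}, 13:8--16, 1980.

\bibitem{Quan26}
K.~Quanrud.
Approximating directed connectivity in almost-linear time.
Preprint.

\bibitem{Schm69}
D.~Schmeidler.
The nucleolus of a characteristic function game.
\emph{SIAM J. Appl. Math.}, 17:1163--1170, 1969.

\bibitem{Schr03}
A.~Schrijver.
\emph{Combinatorial Optimization: Polyhedra and Efficiency}.
Springer, 2003.

\bibitem{ST83}
D.~D.~Sleator and R.~E.~Tarjan.
A data structure for dynamic trees.
\emph{J. Comput. System Sci.}, 26:362--391, 1983.

\bibitem{XF23}
H.~Xiao and Q.~Fang.
Arboricity games: the core and the nucleolus.
\emph{Math. Program.}, 198:1--25, 2023. Corrected version: arXiv:2010.08936.

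\end{thebibliography}

\end{document}
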